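\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\lb}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Whitham modulation for non-integrable perturbations of the Korteweg-de Vries equation in the small dispersion limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation $u_t+6uu_x+\e^2u_{xxx}=f^\e$ as $\e\to0$, with a perturbation of order one which is bounded in $H^1$. The forced KdV equation and the Ostrovsky equation are examples. For all smooth periodic initial data, and for arbitrarily long times after wave breaking, every subsequential limit obeys Whitham's averaged equations in spectral form. The perturbation does not turn the oscillations into a soliton gas: the local Lyapunov exponent and the local density of states remain mutually singular. Where the density of states consists of finitely many regular bands, the oscillations are therefore finite-gap waves, and the band edges solve the forced Whitham equations. The proof combines an exact formula for the gradient of the effective velocity with a renormalization argument.
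\end{abstract}

\section{Introduction}

The subject of this paper is the limit $\e\to0$ for the perturbed Korteweg-de Vries (KdV) equation
\begin{equation}\label{KdV}
u_t+6uu_x+\e^2u_{xxx}=f^\e,\qquad x\in\T=\R/\mathbb Z,\quad 0\le t\le T.
\end{equation}
Neither the perturbation $f^\e$ nor the time $T$ is small. We have two examples in mind. In the forced KdV equation, which models flow over topography \cite{GS}, $f^\e$ is a given smooth function of $x$ and $t$. In the Ostrovsky equation for waves in a rotating fluid \cite{O}, $u$ has zero mean and $f^\e=\Omega\,\partial_x^{-1}u$ with a constant $\Omega$. No inverse scattering transform is known for either.

For $f^\e=0$, inverse scattering describes the limit for large classes of data. The solution follows the Hopf equation until its gradient blows up. Then a zone of oscillations with wavelength $O(\e)$ opens \cite{GP,LL,V,DVZ}. In this zone $u$ is locally a finite-gap wave, for which $\e^2\partial_x^2+u$ has spectrum
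\begin{equation}\label{S}
S=(-\infty,\beta_{2N+1}]\cup\dots\cup[\beta_4,\beta_3]\cup[\beta_2,\beta_1],
\end{equation}
and the edges $\beta_j(x,t)$ obey the Whitham equations \cite{W,FFM}. Claeys and Grava resolved the boundary of the zone for analytic data with one hump. They found Painlev\'e transcendents at the breaking point and at the leading edge \cite{CG1,CG2}, and a train of solitons at the trailing edge, where the band $[\beta_2,\beta_1]$ is born \cite{CG3}. In the spirit of Dubrovin's conjecture on the breaking point \cite{D}, they expected part of this picture to be shared by many other equations.

Any such extension presupposes that the oscillatory zone of a non-integrable equation is still made of Whitham's modulated waves. Formal averaging \cite{FM,Ka} assumes this, and gives for \eqref{KdV}
\begin{equation}\label{Whitham}
\partial_t\beta_j+v_j(\beta_1,\dots,\beta_{2N+1})\,\partial_x\beta_j=f,\qquad j=1,\dots,2N+1,
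\end{equation}
with the Whitham speeds $v_j$ of the unperturbed equation. The closest rigorous results we know for non-integrable equations either stop before breaking \cite{MR,LWZ}, or treat a weak perturbation at fixed dispersion, without spatial modulation \cite{KP}. The difficulty is that the perturbation acts during $1/\e$ periods and moves the spectrum by an amount of order one. Besides finite-gap waves, KdV has a much larger family of local equilibria, the soliton gases \cite{El,EK}. No conservation law of \eqref{KdV} visibly prevents a coherent wave from degrading into a gas. Our aim is to prove that this does not happen.

\begin{Assumptions}\label{ass}\
\begin{itemize}
\item[(a)] $u=u^\e$ and $f^\e$ are smooth real functions on $\T\times[0,T]$ satisfying \eqref{KdV}, and $\|u^\e(\cdot,0)\|_{L^\infty}+\|\e u^\e_x(\cdot,0)\|_{L^2}$ is bounded.
\item[(b)] The family $f^\e$ is bounded in $L^\infty(0,T;H^1(\T))$ and relatively compact in $L^2(\T\times(0,T))$.
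\end{itemize}
\end{Assumptions}

Condition (b) is clear for the forced equation. For the Ostrovsky equation, $\|u\|_{L^2}$ is conserved. Hence $f^\e$ is bounded in $H^1$ and $\partial_tf^\e$ in $H^{-2}$, and (b) follows from the Aubin-Lions lemma.

We describe the oscillations through the local profiles $U^\e_{x,t}(s)=u^\e(x+\e s,t)$. As shown in Section \ref{sec2}, every sequence $\e\to0$ has a subsequence along which $f^\e\to f$ in $L^2$ and
\begin{equation}\label{Young}
\Phi(U^\e_{x,t})\rightharpoonup\E\Phi:=\int\Phi(U)\,d\mathbb P_{x,t}(U)
\end{equation}
weakly on $\T\times(0,T)$, and also on $\T\times\{0\}$. Here $\Phi$ is any bounded continuous function on $C(\R)$, and the $\mathbb P_{x,t}$ are translation invariant probability measures. We fix such a subsequence.

For $\lb=\xi+iy$ with $y>0$, let $\psi_\pm$ be the solutions of $\psi''+U\psi=\lb\psi$ which are square integrable at $\pm\infty$, and put $p_\pm=\mp\psi_\pm'(0)/\psi_\pm(0)$. The profile $U$ is called \emph{reflectionless} on a set $Z\subset\R$ if $p_+(\xi+i0)=-\overline{p_-(\xi+i0)}$ for almost every $\xi\in Z$. The averaged conserved densities and fluxes of KdV are generated by
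\begin{equation}\label{wW}
w(\lb;x,t)=\E\,p_+,\qquad W(\lb;x,t)=\E\big[(2U(0)+4\lb)p_+\big].
\end{equation}
The function $\gamma=\Re w$ and its derivative $\gamma_y$ are positive and harmonic. The boundary value $\gamma(\xi)$ is the local \emph{Lyapunov exponent}. The weak limit $n(d\xi)$ of $\gamma_y(\xi+iy)\,d\xi$ as $y\downarrow0$ is $\pi$ times the local \emph{density of states}; compare \cite{JM}. We write $\rho(\xi)$ for the density of the absolutely continuous part of $n$.

For a finite-gap wave, $\gamma=0$ on the bands and $\rho=0$ in the gaps. In a gas, $\gamma\rho>0$ on a set of positive measure, and $\rho/\gamma$ plays the role of an occupation number.

\begin{theorem}\label{thm1}
Let Assumptions \ref{ass} hold. Suppose that, for some $M_0$, the initial Lyapunov exponent $\gamma(\xi;x,0)$ vanishes for almost all $x$ and almost all $\xi<M_0$. Put
\[
F=\sup_\e\|f^\e\|_{L^\infty},\qquad M_-=M_0-FT,\qquad M_+=\sup_{\e,x}u^\e(x,0)+FT .
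\]
\begin{itemize}
\item[(i)] For almost every $(x,t)$, $\gamma$ vanishes almost everywhere below $M_-$. Moreover $\mathbb P_{x,t}$-almost every profile is reflectionless on $\{\gamma=0\}$ and satisfies $M_-\le U\le2M_+-M_-$.
\item[(ii)] For $\Im\lb>0$,
\begin{equation}\label{FFM}
\partial_tw+\partial_xW+f\,\partial_\lb w=0 .
\end{equation}
There is a locally bounded function $v(\xi;x,t)$, nondecreasing in $\xi$, such that $\Re W$ and $\partial_y\Re W$ have the boundary values $v\gamma$ and $vn$. Both $\mu=\gamma$ and $\mu=n$ solve
\begin{equation}\label{kin}
\partial_t\mu+\partial_x(v\mu)+f\,\partial_\xi\mu=0 .
\end{equation}
\item[(iii)] For every bounded continuous function $h$ on $[0,\infty)$, the function $\mu=\gamma\,h(\rho/\gamma)$, taken to be $0$ where $\gamma=0$, solves \eqref{kin} as well.
\end{itemize}
All equations hold in the sense of distributions, with the initial values given by $\mathbb P_{x,0}$.
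\end{theorem}

Part (iii) says that the occupation number is transported without mixing. Its main consequence concerns data which do not oscillate.

\begin{theorem}\label{thm2}
Let Assumptions \ref{ass} hold with $u^\e(\cdot,0)=u_0$, an arbitrary smooth function. Then Theorem \ref{thm1} applies with $M_0=\min u_0$, and
\begin{equation}\label{nogas}
\gamma(\xi;x,t)\,\rho(\xi;x,t)=0\qquad\text{almost everywhere in }\R\times\T\times(0,T).
\end{equation}
For almost every $(x,t)$, almost every profile is therefore reflectionless on $\{\rho>0\}$.

At almost every point $(x,t)$ where the support of $n$ has the form \eqref{S} and $\rho>0$ almost everywhere on it, almost every profile is a finite-gap potential with spectrum $S$. If this is the case on an open set, with distinct edges $\beta_j$ of class $C^1$, then the edges satisfy \eqref{Whitham} there.
\end{theorem}

\begin{remark}
The functions $\Re w$ and $\Re W$ are logarithmic potentials of $n$ and $vn$. The relation $\Re W=v\gamma$ in (ii) is thus the equation of state of El's kinetic theory \cite{El,EK}; see \cite{Do} for recent work on the unperturbed gas. The force term in \eqref{kin} was proposed in generalized hydrodynamics by Doyon and Yoshimura \cite{DY}. That the kinetic equation reduces to the Whitham equations when $\gamma\rho=0$ was shown, for $f=0$ and finitely many bands, in \cite{CERT}. For the Ostrovsky equation, the force in \eqref{kin} is the self-consistent field $f=\Omega\,\partial_x^{-1}\E U(0)$.
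\end{remark}

\begin{remark}
Where the profile is a constant $u$, we have $v(\xi)=2u+4\xi$ for $\xi>u$. This is the speed of a soliton of height $2(\xi-u)$ on the background $u$, like those found at the trailing edge in \cite{CG3}. Equation \eqref{kin} makes the spectral parameter drift at the rate $f$.
\end{remark}

\begin{remark}
Several things are not proved here. We do not show that weak solutions of \eqref{kin} are unique, so the limit could depend on the subsequence. We do not show that the number of bands is finite, and we do not exclude a singular part of $n$. This is why the second half of Theorem \ref{thm2} assumes regular bands. Nor do we extend the fine edge expansions of \cite{CG2,CG3} to \eqref{KdV}. Theorem \ref{thm1} and \eqref{nogas} need no hypothesis on the solution at positive times.
\end{remark}

\begin{remark}
Part (iii) does not follow formally from part (ii), since two densities carried by the same rough velocity field can mix. Here $v$ has no known regularity in $x$, and the force couples different values of $\xi$. The key is the identity \eqref{key} below, which gives $\gamma\,\partial_\xi v\le C$ locally in $\xi$. This allows a commutator argument in the manner of DiPerna and Lions \cite{DL}, carried out in a mass coordinate as for one-dimensional transport \cite{BJ}. We also use Kotani's argument \cite{Ko}, Craig's trace formula \cite{Cr}, and local conservation laws for the Green's function like those in \cite{KV}.
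\end{remark}

Section \ref{sec2} contains bounds and balance laws for the Weyl functions at fixed $\e$. In Section \ref{section3} we pass to the limit, construct the velocity $v$, and prove that no mixing occurs.

\section{Weyl functions and balance laws}\label{sec2}

\subsection{Weyl functions}

Let $\mathcal U$ be the set of real continuous functions $U$ such that $\int U\varphi^2\le\int\varphi'^2+M_+\int\varphi^2$ for all $\varphi\in C_c^\infty(\R)$. It is closed under locally uniform convergence. We use the following classical facts.

Every $U\in\mathcal U$ is in the limit point case at both ends \cite{Ha}, and $p_\pm$ depend continuously on $U\in\mathcal U$. As functions of $\lb$, they map the upper half plane $\mathbb C_+$ into itself and extend analytically, with real values, to $(M_+,\infty)$. The diagonal Green's function $g=1/(p_++p_-)$ has $\Im g<0$ in $\mathbb C_+$ and is positive on $(M_+,\infty)$. By \cite{At},
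\begin{equation}\label{gasym}
2\sqrt\lb\,g=1+\frac{U(0)}{2\lb}+o(\lb^{-1})\qquad\text{as }\lb\to i\infty .
\end{equation}
We also introduce the positive quantities
\begin{equation}\label{theta}
\theta_\pm=\frac{y}{\Im p_\pm}=\frac{|\psi_\pm(0)|^2}{\int_{\R_\pm}|\psi_\pm|^2\,ds}.
\end{equation}
We abbreviate $p=p_+=a+ib$, $\theta=\theta_+$ and $D=\partial_\lb p$. Since $|\Im g|=|g|^2\Im(p_++p_-)$,
\begin{equation}\label{gbound}
y|g|\le\theta,\qquad y|g|^2\le\theta\,|\Im g| .
\end{equation}

Evaluated on $U^\e_{x,t}$, all these quantities are smooth functions on $\T\times[0,T]$. They satisfy the Riccati equations
\begin{equation}\label{Ric}
\pm\e\,\partial_xp_\pm=p_\pm^2-\lb+u ,
\end{equation}
from which we obtain
\begin{equation}\label{ids}
\begin{gathered}
\e g_x=(p_--p_+)g=1-2pg,\qquad \e^2g_{xx}=2(\lb-u-p_+p_-)g,\qquad \e(gD)_x=D-g,\\
\theta_\pm=2\Re p_\pm\mp\e\,(\ln\Im p_\pm)_x,\qquad \e\theta_x=\theta^2-2a\theta .
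\end{gathered}
\end{equation}

\subsection{A priori bounds}

\begin{proposition}\label{apriori}
All profiles $U^\e_{x,t}$ belong to $\mathcal U$, and $\|u\|_{L^3(\T)}+\|\e u_x\|_{L^2(\T)}\le C$. For $\lb$ in a compact subset of $\mathbb C_+$, the functions $p_\pm$, $\theta_\pm$, $1/\theta_\pm$, $g$ and $D$ are bounded in $L^6(\T)$. The bounds are uniform in $t\in[0,T]$ and $0<\e\le1$.
\end{proposition}

\begin{proof}
Clearly $\|u\|_{L^2}\le C$. The top of the spectrum of $\e^2\partial_x^2+u$ is a simple periodic eigenvalue, with normalized eigenfunction $\varphi$. The KdV flow does not move it, so its time derivative is $\int f^\e\varphi^2\le F$. It therefore stays below $M_+$, which is the first claim.

Take the real value $\lb=\lb_0:=M_++2$ and put $q=\e p_x$, so that $u=\lb_0-p^2+q$. Integration by parts gives $\int u^2=\int(\lb_0-p^2)^2+\int q^2$ and
\[
H:=\int_\T\Big(\frac{\e^2u_x^2}2-u^3\Big)dx=\int_\T\Big(\frac{\e^2q_x^2}2+5p^2q^2-3\lb_0q^2+(p^2-\lb_0)^3\Big)dx .
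\]
Since $\e u_x=\e q_x-2pq$, it follows that $\|\e u_x\|_{L^2}^2\le C(H+C)$. On the other hand,
\[
\frac{dH}{dt}=\int_\T(\e^2u_xf^\e_x-3u^2f^\e)\,dx\le C+C\|\e u_x\|_{L^2}.
\]
Hence $|H|$ and $\|\e u_x\|_{L^2}$ are bounded. Testing the spectral bound with the positive part $u_+$ gives $\int u_+^3\le\e^2\int u_x^2+M_+\int u_+^2$. The bound on $H$ then controls the negative part in $L^3$ as well.

For real $\lb>M_+$, multiplying \eqref{Ric} by $p^4$ gives $\|p\|_{L^6}^2\le\|\lb-u\|_{L^3}$. Let $p_0$ and $p_1$ be the values of $p$ at $\lb_0$ and $\lb_0-1$, and let $d=p_0-p_1>0$. By \eqref{Ric}, $d^{-2}=(p_0+p_1)d^{-1}+\e(d^{-1})_x$. Multiplying by $d^{-4}$, we find $\|1/d\|_{L^6}\le\|p_0+p_1\|_{L^6}$.

The Nevanlinna measure $\tau$ of $p$ is carried by $(-\infty,M_+]$, and
\[
d=\int\frac{d\tau(z)}{(\lb_0-z)(\lb_0-1-z)},\qquad
\frac1\theta=\int\frac{d\tau(z)}{|\lb-z|^2},\qquad
\frac{p-p_0}{\lb-\lb_0}=\int\frac{d\tau(z)}{(\lb-z)(\lb_0-z)} .
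\]
For $\lb$ in a compact subset of $\mathbb C_+$, $1/\theta$ is thus comparable to $d$, and $|p-p_0|\le Cd$. The same argument applies to $p_-$. The bounds on $g$ and $D$ follow from \eqref{gbound} and Cauchy's formula.
\end{proof}

By the proposition, $\int_\T\|U^\e_{x,t}\|^2_{H^1(-L,L)}dx\le CL$ for all $L$. The profiles are therefore tight in $\mathcal U$, and the fundamental theorem on Young measures \cite{Ba} gives \eqref{Young} along a subsequence. The convergence extends to every continuous $\Phi$ on $\mathcal U$ for which $\Phi(U^\e_{x,t})$ is bounded in some $L^q$, $q>1$. Translation invariance follows from $U^\e_{x,t}(\cdot+s)=U^\e_{x+\e s,t}$.

\subsection{Balance laws}

Define
\[
c=2u+4\lb,\qquad V=8\xi-2u-4|p|^2,\qquad J=(8\lb-2u+4p_+p_-)\,g ,
\]
and let $r_\pm=\partial_tp_\pm+(cp_\pm\pm\e u_x)_x$ and $r=r_+$. For $f^\e=0$, the $r_\pm$ vanish.

\begin{proposition}\label{balance}
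We have $|r_\pm|\le F/\theta_\pm$, and
\begin{align}
&p_t+(cp)_x+f^\e g=\e\,(gr-u_x)_x,\label{plaw}\\
&\theta_t+\big(\theta V+\e\,b^{-1}\Im r\big)_x=2\Re r,\label{tlaw}\\
&g_t+J_x=-g^2(r_++r_-).\label{glaw}
\end{align}
The fluxes are related by
\begin{align}
\theta V&=2\Re(cp)+\e\big(2u_x+(\ln b)_t-b^{-1}\Im r\big),\label{flux1}\\
J&=\partial_\lb(cp)+\e\big((gD)_t+g^2(r_++r_-)D-g\,\partial_\lb r\big).\label{flux2}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{Ric}, $r=p_t+6(\lb-p^2)p_x+\e^2p_{xxx}$. Miura's identity
\[
u_t+6uu_x+\e^2u_{xxx}=-(2p-\e\partial_x)r
\]
gives $\e r_x=2pr+f^\e$. The only bounded solution of this equation is
\[
r(x)=-\int_0^\infty f^\e(x+\e s)\,\frac{\psi_+(s)^2}{\psi_+(0)^2}\,ds,
\]
where $\psi_+$ belongs to $U^\e_{x,t}$. Hence $|r|\le F/\theta$, and $r_-$ is treated in the same way. Combining $\e r_x=2pr+f^\e$ with \eqref{ids}, we get $\e(gr)_x=r+f^\e g$, which is \eqref{plaw}.

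The imaginary part of the definition of $r$ reads $b_t=\Im r-((2u+4\xi)b+4ya)_x$. Insert $\e b_x=(2a-\theta)b$ and $\e a_x=a^2-b^2-\xi+u$. This gives
\[
\e(\ln b)_t=\e b^{-1}\Im r-2\e u_x-(2u+4\xi)(2a-\theta)-4\theta(a^2-b^2-\xi+u).
\]
Since $\Re(cp)=(2u+4\xi)a-4\theta b^2$, this is \eqref{flux1}. Equation \eqref{tlaw} follows by differentiating $\theta=2a-\e(\ln b)_x$ in time.

Adding the equations for $p_\pm$, we find
\begin{equation}\label{gt}
g_t+cg_x-c_xg=-g^2(r_++r_-).
\end{equation}
By \eqref{Ric}, $(p_+p_-g)_x=(u-\lb)g_x$, so that $J_x=cg_x-c_xg$. This proves \eqref{glaw}. Finally, $D_t+(4p+cD)_x=\partial_\lb r$. Together with \eqref{gt} and \eqref{ids}, this yields
\[
\e(gD)_t=-c(D-g)-4g(p^2-\lb+u)+\e\big(g\,\partial_\lb r-g^2(r_++r_-)D\big),
\]
and \eqref{flux2} follows because $1-gp=gp_-$.
\end{proof}

By Propositions \ref{apriori} and \ref{balance}, $cp$, $\theta V$ and $J$ are bounded in $L^2$. The functions $r_\pm$, $\partial_\lb r$ and $g^2(r_++r_-)$ are bounded in $L^6$; for the last one, note that $|g^2(r_++r_-)|\le F|g|/y$. Also $|b^{-1}\Im r|\le F/y$.

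\section{Asymptotic analysis of the balance laws}\label{section3}

Primes now denote derivatives in $\lb$. We write $\chi=\Re W$ and $\langle\lb\rangle=1+|\lb|$.

\subsection{Averaged equations}

In \eqref{ids}, \eqref{plaw}, \eqref{flux1} and \eqref{flux2}, every term which carries a factor $\e$ tends to zero in distributions. The same is true of $\Re(p_--p_+)=\e(\ln|g|)_x$. Since $f^\e$ converges strongly, we obtain \eqref{FFM} with its initial condition, together with
\begin{equation}\label{avg}
\begin{gathered}
\E g=w',\qquad \E\theta_\pm=2\gamma,\qquad \E[pg]=\tfrac12,\qquad \E[\theta p]=\tfrac12\E\theta^2+iy,\\
\E[\theta V]=2\chi,\qquad W'=\E J=\E\big[(12\lb-6U(0))g\big].
\end{gathered}
\end{equation}
The first line also holds at $t=0$. By Harnack's inequality, the integrands are dominated, locally uniformly in $\lb$, by integrable functions built from their ingredients at $\lb=i$. The exceptional set of points $(x,t)$ can therefore be chosen independently of $\lb$, and $w$, $W$ are analytic in $\lb$. In particular $\gamma>0$ and $\gamma_y=\E|\Im g|>0$, as stated in the introduction.

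We now use the div-curl lemma \cite{Mu}: if two sequences of planar vector fields converge weakly in $L^2$ and have divergences bounded in $L^2$, then their determinant converges in distributions to the determinant of the limits. Applied to \eqref{tlaw} and \eqref{glaw}, it gives
\[
\E[\theta(J-gV)]=2(\gamma W'-\chi w').
\]
Since $p_-+\bar p=1/g-2ib$ and $\theta b=y$,
\[
\theta(J-gV)=\theta g\big(8iy+4p(p_-+\bar p)\big)=4\theta p+8iy\,g(\theta-p).
\]
Define $v(\lb)=\chi(\lb)/\gamma(\lb)$ in $\mathbb C_+$. By \eqref{avg} and the Cauchy-Riemann equations, we arrive at
\begin{equation}\label{key}
\gamma^2\,(v_\xi-iv_y)=\gamma W'-\chi w'=\E\theta^2+4iy\,\E[\theta g].
\end{equation}

\subsection{Reflectionless profiles}

We begin with Kotani's argument \cite{Ko}. With $b_\pm=\Im p_\pm$,
\[
\frac14\Big(\frac1{b_+}+\frac1{b_-}\Big)-|\Im g|
=\frac14\Big(\frac1{b_+}+\frac1{b_-}\Big)|g|^2\,|p_++\bar p_-|^2\ge|g|^3\,|p_++\bar p_-|^2 .
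\]
Taking expectations, we get
\begin{equation}\label{Kot}
\gamma/y-\gamma_y\ge\E\big[\,|g|^3|p_++\bar p_-|^2\big].
\end{equation}
For almost every $\xi$, $\gamma_y(\xi+iy)\to\rho(\xi)<\infty$. If also $\gamma(\xi)=0$, then $\gamma(\xi+iy)/y\to\rho(\xi)$, and the left side of \eqref{Kot} tends to zero. For each $U$, the boundary values of $p_\pm$ and $g$ are finite and nonzero almost everywhere. By Fatou's lemma and Fubini's theorem, almost every profile is reflectionless on $\{\gamma=0\}$. This property is inherited by all translates of the profile.

Next we show that $\gamma=0$ below $M_-$. Let $\zeta$ be a smooth, bounded, nonincreasing function with bounded derivative, which is positive on $(-\infty,M_0)$ and zero elsewhere. Then $\varphi=e^\xi\zeta(\xi+Ft)$ satisfies $\varphi_t+f\varphi_\xi\le F\varphi$. For fixed $y$, $\gamma$ grows at most polynomially in $\xi$, by Harnack's inequality. We may therefore test the real part of \eqref{FFM} with $\varphi$, and obtain for almost every $t$
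\[
\iint\gamma(\xi+iy;x,t)\,\varphi(\xi,t)\,d\xi\,dx\le e^{Ft}\iint\gamma(\xi+iy;x,0)\,\varphi(\xi,0)\,d\xi\,dx .
\]
As $y\downarrow0$, the right side decreases to zero. Thus $\gamma(\xi)=0$ for almost every $\xi<M_-$.

Let $U\in\mathcal U$ be reflectionless on $(-\infty,M_-)$, so that $g(\xi+i0)$ is purely imaginary there. The function $\ln(2\sqrt{\lb-M_+}\,g)$ has bounded imaginary part in $\mathbb C_+$. The boundary values of this imaginary part vanish outside $[M_-,M_+]$ and lie in $[-\frac\pi2,\frac\pi2]$ inside. Hence, as in \cite{Cr},
\[
2\sqrt{\lb-M_+}\;g=\exp\int_{M_-}^{M_+}\frac{\eta(z)}{\lb-z}\,dz,\qquad|\eta|\le\tfrac12 .
\]
Comparison with \eqref{gasym} gives $U(0)=M_++2\int\eta$, so that $|U(0)-M_+|\le M_+-M_-$. The same holds for all translates of $U$. This proves part (i) of Theorem \ref{thm1}.

From now on all profiles are uniformly bounded, and constants do not depend on $(x,t)$. For such profiles $|p(i)|\le C$. Moreover, any solution of $\psi''=(\lb-U)\psi$ satisfies $|\psi(0)|^2\le C\ell^{-1}\int_0^\ell|\psi|^2$ with $\ell=\langle\lb\rangle^{-1/2}$. Using \eqref{theta}, \eqref{avg} and Harnack's inequality, we get
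\begin{equation}\label{bounds}
\theta\le C\langle\lb\rangle^{1/2},\qquad
\frac{y}{C\langle\lb\rangle^{2}}\le\gamma(\lb)\le C\langle\lb\rangle^{1/2},\qquad|v(i)|\le C .
\end{equation}
Since $\gamma_y\le\gamma/y$ by \eqref{Kot}, and since $\rho=\lim\gamma/y$ almost everywhere on $\{\gamma=0\}$, it follows that
\begin{equation}\label{nbounds}
n([\xi-1,\xi+1])\le C\langle\xi\rangle^{1/2},\qquad
\rho(\xi)\ge\frac1{C\langle\xi\rangle^2}\quad\text{a.e. on }\{\gamma=0\}.
\end{equation}
The second bound is of the type found by Deift and Simon \cite{DS}. It shows that $\gamma+\rho>0$ almost everywhere. Finally, $n$ has no atoms, because $\int_0^1\gamma_y(\xi+iy)\,dy$ is finite for every $\xi$.

\subsection{The effective velocity}

\begin{proposition}\label{vel}
For almost every $(x,t)$ there is a nondecreasing function $v(\xi)$ with $|v(\xi)|\le C\langle\xi\rangle^4$ such that, as $y\downarrow0$, $\chi\to v\gamma$ and $\chi_y\to vn$ in the sense of distributions in $\xi$. For all real $\xi_1$ and $\xi_2$,
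\begin{equation}\label{Lip}
\gamma(\xi_1)\,|v(\xi_1)-v(\xi_2)|\le C\,(1+|\xi_1|+|\xi_2|)^{1/2}\,|\xi_1-\xi_2| .
\end{equation}
\end{proposition}

\begin{proof}
The real and imaginary parts of \eqref{key} are
\[
\gamma^2v_\xi=\E\big[\theta^2+4y\theta|\Im g|\big],\qquad \gamma^2v_y=-4y\,\E[\theta\Re g].
\]
By \eqref{gbound},
\[
4y\theta|g|\le4\theta\sqrt{y\theta|\Im g|}\le\theta^2+4y\theta|\Im g|\le5\theta^2 .
\]
As $\E\theta^2\le C\langle\lb\rangle^{1/2}\gamma$ by \eqref{bounds}, we conclude that
\begin{equation}\label{cone}
|v_y|\le v_\xi\le C\langle\lb\rangle^{1/2}/\gamma .
\end{equation}
In particular, $v(\xi'+iy')\ge v(\xi+iy)$ whenever $\xi'-\xi\ge|y'-y|$. The limit $v(\xi)=\lim_{y\downarrow0}v(\xi+y+iy)$ therefore exists, is nondecreasing in $\xi$, and satisfies
\begin{equation}\label{squeeze}
v(\xi-y)\le v(\xi+iy)\le v(\xi+y).
\end{equation}
Integrating \eqref{cone} along the line $y=1$ and using \eqref{bounds} and \eqref{squeeze}, we obtain the growth bound.

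Let $\ell=|\xi_1-\xi_2|$. By \eqref{squeeze}, both $v(\xi_1)$ and $v(\xi_2)$ lie between the values of $v$ at $\xi_1\pm2\ell+i\ell$. On the segment joining these two points, Harnack's inequality gives $\gamma\ge C^{-1}\gamma(\xi_1+i\ell)\ge C^{-1}\gamma(\xi_1)$. Integrating \eqref{cone} along the segment proves \eqref{Lip}.

The convergence $\chi\to v\gamma$ follows from \eqref{squeeze}. Next, $\chi_y=v\gamma_y+\gamma v_y$. The first term tends to $vn$ by \eqref{squeeze}, because $v$ has only countably many jumps and $n$ has no atoms. For the second term, let $\xi$ range over a bounded interval $I$, and let $y\le1$. We have $\E\theta^2\le\gamma^2v_\xi$, and $\E|g|^2\le C\gamma_y/y$ by \eqref{gbound}. The Cauchy-Schwarz inequality gives $\gamma|v_y|\le C\sqrt{y\,v_\xi\,\gamma_y}$. Hence
\[
\int_I\gamma|v_y|\,d\xi\le C\sqrt y\,\Big(\int_Iv_\xi\,d\xi\Big)^{1/2}\Big(\int_I\gamma_y\,d\xi\Big)^{1/2}\le C\sqrt y . \qedhere
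\]
\end{proof}

The real part of \eqref{FFM} is $\gamma_t+\chi_x+f\gamma_\xi=0$. We let $y\downarrow0$ in this equation and in its $y$-derivative. All the bounds are uniform in $(x,t)$, so we obtain \eqref{kin} for $\gamma$ and for $n$. This proves part (ii) of Theorem \ref{thm1}.

\subsection{Regularization in the mass coordinate}

For $t<0$, let $\gamma$ and $n$ be equal to their initial values, and put $v=f=0$. Then \eqref{kin} holds across $t=0$. We work on $Q=\T\times(-1,T)\times(-R,R)$, with variables $(x,t,\xi)$ and an arbitrary fixed $R$.

First we regularize in $\xi$. Let $k(z)=\frac12e^{-|z|}$, and write $k_\delta(z)=\delta^{-1}k(z/\delta)$ for $0<\delta\le1$; other kernels are rescaled in the same way. Put
\[
A=k_\delta*\gamma,\quad B=k_\delta*n,\quad A_1=k_\delta*(v\gamma),\quad B_1=k_\delta*(vn),
\]
and $m=A+B$, $m_1=A_1+B_1$. For fixed $\delta$ these functions are bounded on $Q$, and $m$ is bounded away from zero by \eqref{nbounds} and part (i). They satisfy
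\begin{equation}\label{AB}
A_t+\partial_xA_1+fA_\xi=0,\qquad B_t+\partial_xB_1+fB_\xi=0,\qquad \delta|A_\xi|\le A,\qquad\delta|B_\xi|\le B .
\end{equation}

Since $v$ is rough in $x$, we cannot convolve in $x$. Instead we average over intervals of mass $\delta$. Regard all functions as periodic in $x\in\R$, and let
\[
X(x,x')=\int_x^{x'}m\,dx'',\qquad \alpha(x)=\int K_\delta\big(X(x,x')\big)A(x')\,dx' .
\]
Here $K\ge0$ is smooth and even, is supported in $[-1,1]$, and has integral $1$. We have $\int K_\delta(X)m(x')\,dx'=1$, so $0\le\alpha\le1$. The function $\alpha$ is a regularization of $\gamma/(\gamma+\rho)$.

Let $\mathcal D=\partial_t+(m_1/m)(x)\,\partial_x+f(x)\,\partial_\xi$. By \eqref{AB},
\[
\mathcal DX=-m_1(x')+Y,\qquad Y(x,x')=\int_x^{x'}\big(f(x)-f(x'')\big)m_\xi(x'')\,dx'' .
\]
We apply $\mathcal D$ to the definition of $\alpha$ and integrate by parts in $x'$. We then subtract $\alpha(x)$ times the same identity for $\int K_\delta(X)m\,dx'=1$. The result is $\mathcal D\alpha=I_1+I_2+I_3$, where
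\begin{align*}
I_1&=\int K_\delta'(X)\,(BA_1-AB_1)(x')\,dx',\\
I_2&=\int K_\delta'(X)\,Y\,\big(A(x')-\alpha(x)m(x')\big)\,dx',\\
I_3&=\int K_\delta(X)\big(f(x)-f(x')\big)\big(A_\xi(x')-\alpha(x)m_\xi(x')\big)\,dx' .
\end{align*}
Consequently, for $G\in C^1([0,1])$,
\begin{equation}\label{ren}
\partial_t\big(mG(\alpha)\big)+\partial_x\big(m_1G(\alpha)\big)+f\,\partial_\xi\big(mG(\alpha)\big)=mG'(\alpha)(I_1+I_2+I_3).
\end{equation}
To justify this computation at fixed $\delta$, mollify the linear equations \eqref{AB} in $(x,t)$, treating $fA_\xi$ and $fB_\xi$ as bounded sources. No derivative in $x$ or $t$ remains in $I_1$, $I_2$, $I_3$, so the mollifier can be removed by bounded convergence.

\subsection{Estimates for the commutators}

We take $G$ to vanish near $0$, so that $|G(\alpha)|+|G'(\alpha)|\le C\alpha$. The right side of \eqref{ren} will be controlled by the following functions:
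\begin{gather*}
\widehat\alpha(x)=\frac1\delta\int_{|X(x,x')|\le2\delta}A(x')\,dx',\qquad
\sigma=\frac{|BA_1-AB_1|}\delta,\qquad
\widetilde m=\widetilde k_\delta*(\gamma+n),\\
e(x'')=\frac1{\delta^2}\iint_{x,\,x'\in\mathcal J(x'')}m(x)\Big(|A(x')-\alpha(x)m(x')|+\delta|A_\xi(x')|+\delta|B_\xi(x')|\Big)dx'\,dx .
\end{gather*}
Here $\widetilde k=(1+|z|)^4k$ and $\mathcal J(x'')=\{x:|X(x'',x)|\le\delta\}$. Note that $\widehat\alpha\le4$, and that $e\le8$ by \eqref{AB}.

If $|X(x,x')|\le\delta$, then $\alpha(x)\le C\widehat\alpha(x')$. Also $\int|K_\delta'(X)|m(x)\,dx=C/\delta$. By Fubini's theorem,
\begin{equation}\label{I1}
\int_\T m\,|G'(\alpha)I_1|\,dx\le C\int_\T\widehat\alpha\,\sigma\,dx .
\end{equation}
On the support of the kernel, both $|Y|$ and $|f(x)-f(x')|$ are at most the integral of $|f_x|$ between $x$ and $x'$; for $Y$ this uses $\delta|m_\xi|\le m$. If $x''$ lies between $x$ and $x'$, then $x,x'\in\mathcal J(x'')$. Another application of Fubini's theorem gives
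\begin{equation}\label{I23}
\int_\T m\,(|I_2|+|I_3|)\,dx\le C\int_\T|f_x|\,e\,dx .
\end{equation}
Finally,
\[
BA_1-AB_1=\iint k_\delta(\xi-\xi_1)k_\delta(\xi-\xi_2)\big(v(\xi_1)-v(\xi_2)\big)\gamma(\xi_1)\,d\xi_1\,n(d\xi_2).
\]
Proposition \ref{vel}, and in particular \eqref{Lip}, therefore gives on $Q$
\begin{equation}\label{dom}
\sigma+m+|m_1|\le C\widetilde m .
\end{equation}

\begin{proposition}\label{limits}
Along any sequence $\delta\to0$, we have almost everywhere in $Q$
\[
m\to\gamma+\rho,\quad m_1\to v(\gamma+\rho),\quad
\alpha\to\frac\gamma{\gamma+\rho},\quad\widehat\alpha\to\frac{4\gamma}{\gamma+\rho},\quad\sigma\to0,\quad e\to0 .
\]
Moreover, the functions $\widehat\alpha\,\widetilde m$ are uniformly integrable on $Q$.
\end{proposition}

\begin{proof}
Fix $(x,t)$. Almost every $\xi$ is a Lebesgue point of $\gamma$ and of $n$, and a point of differentiability of the monotone function $v$. At such a point $A\to\gamma$ and $B\to\rho$. Since $k$ is even, $A_1-v(\xi)A$ and $B_1-v(\xi)B$ are $o(\delta)$. This gives the limits of $m$, $m_1$ and $\sigma$.

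Now fix only $t$. Almost every $(x,\xi)$ is a Lebesgue point of the planar measures $\gamma\,d\xi\,dx$ and $n(d\xi)\,dx$, with densities $\gamma_*=\gamma(\xi;x,t)$ and $\rho_*=\rho(\xi;x,t)$, and has $\gamma_*+\rho_*>0$. The kernels $k$ and $k'$ decay exponentially, and $\int k'=0$. Hence, for every $L$,
\[
\frac1\delta\int_{|x'-x|\le L\delta}\big(|A-\gamma_*|+|B-\rho_*|+\delta|A_\xi|+\delta|B_\xi|\big)(x')\,dx'\to0 .
\]
Take $L=3/(\gamma_*+\rho_*)$. For small $\delta$, the interval $\{x':|X(x,x')|\le2\delta\}$ is then contained in $\{|x'-x|\le L\delta\}$. It follows that $\alpha\to\gamma_*/(\gamma_*+\rho_*)$ uniformly on $\mathcal J(x)$, that $\widehat\alpha(x)$ has the stated limit, and that $e(x)\to0$.

By the symmetry of $|X|$, we have $\int_\T m\widehat\alpha\,dx=4\int_\T A\,dx$. Since $A\to\gamma$ in $L^1(Q)$ and $m\widehat\alpha\to4\gamma$ almost everywhere, Scheff\'e's lemma shows that $m\widehat\alpha$ converges in $L^1(Q)$. For any $\Lambda>0$,
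\[
\widehat\alpha\,\widetilde m\le(1+\Lambda)^4\,m\widehat\alpha+4\,\big(\widetilde k\,\mathbf 1_{|z|>\Lambda}\big)_\delta*(\gamma+n).
\]
By \eqref{bounds} and \eqref{nbounds}, the $L^1(Q)$ norm of the last term tends to zero as $\Lambda\to\infty$, uniformly in $\delta$. This proves the uniform integrability.
\end{proof}

Let $h\in C^1([0,\infty))$ have compact support, and choose $G(\alpha)=\alpha\,h((1-\alpha)/\alpha)$. By \eqref{dom}, Proposition \ref{limits} and Vitali's theorem, we have in $L^1(Q)$
\[
mG(\alpha)\to\gamma\,h(\rho/\gamma),\qquad m_1G(\alpha)\to v\gamma\,h(\rho/\gamma),\qquad\widehat\alpha\,\sigma\to0 .
\]
Also $|f_x|\,e\to0$ in $L^1(Q)$, by dominated convergence. In view of \eqref{I1} and \eqref{I23}, the right side of \eqref{ren} tends to zero in $L^1(Q)$.

Thus $\gamma\,h(\rho/\gamma)$ solves \eqref{kin}. The equation holds across $t=0$, so it includes the initial condition. A general bounded continuous $h$ is reached by bounded pointwise approximation. The proof of Theorem \ref{thm1} is complete.

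\subsection{Slowly varying data and the Whitham equations}

Suppose now that $u^\e(\cdot,0)=u_0$. The initial profile at $x$ is the constant $u_0(x)$, so that $w=\sqrt{\lb-u_0}$ and
\[
\gamma(\xi;x,0)=(\xi-u_0(x))_+^{1/2},\qquad\rho(\xi;x,0)=\tfrac12(u_0(x)-\xi)^{-1/2}\,\mathbf 1_{\xi<u_0(x)} .
\]
Theorem \ref{thm1} applies with $M_0=\min u_0$. We use part (iii) with $h(z)=z/(1+z)$. The function $\gamma\rho/(\gamma+\rho)$ is nonnegative, vanishes outside $M_-\le\xi\le M_+$, and solves \eqref{kin}. Its integral over $x$ and $\xi$ is therefore constant in time, and it is zero initially. This proves \eqref{nogas}. By part (i), almost every profile is reflectionless on $\{\rho>0\}$.

Assume that the support of $n$ is a set $S$ of the form \eqref{S}, with $\rho>0$ almost everywhere on $S$. The measure $n$ is the expectation of the boundary measure of $|\Im g|$. By translation invariance, almost every profile has its spectrum in $S$. It is also reflectionless on $S$. Such a profile is a finite-gap potential with spectrum $S$, and
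\[
g=\frac{\prod_{j=1}^N(\lb-\mu_j)}{2\sqrt{\Pi(\lb)}},\qquad\Pi(\lb)=\prod_{j=1}^{2N+1}(\lb-\beta_j),
\]
with one point $\mu_j$ in each closed gap \cite{Cr}.

By \eqref{avg} and \eqref{gasym}, there are real polynomials $P_1$ and $P_2$ such that, for large $\lb$,
\[
w'=\frac{P_1}{\sqrt\Pi}=\frac1{2\sqrt\lb}+O(\lb^{-3/2}),\qquad
W'=\frac{P_2}{\sqrt\Pi}=6\sqrt\lb+O(\lb^{-3/2}).
\]
In particular $\gamma$ and $\chi$ are continuous up to the real axis. They vanish on $S$, because $\chi=v\gamma$. The integrals of $w'$ and $W'$ over each gap are therefore zero. These conditions identify $dw$ and $dW$ as the quasi-momentum and quasi-energy differentials of $S$. The polynomial $P_1$ has degree $N$ and a zero in each open gap, so $P_1(\beta_j)\ne0$. The Whitham speeds are $v_j=P_2(\beta_j)/P_1(\beta_j)$, see \cite{FFM}.

Finally, let the edges be distinct and of class $C^1$ on an open set. Differentiating \eqref{FFM} in $\lb$ gives $\partial_tw'+\partial_xW'+f\partial_\lb w'=0$, which now holds pointwise almost everywhere. The coefficient of $(\lb-\beta_j)^{-3/2}$ in this identity yields
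\[
P_1(\beta_j)\,(\partial_t\beta_j-f)+P_2(\beta_j)\,\partial_x\beta_j=0 .
\]
This is \eqref{Whitham}, and Theorem \ref{thm2} follows.

\begin{thebibliography}{99}\small
\bibitem{At} F.V. Atkinson, On the location of the Weyl circles, Proc. Roy. Soc. Edinburgh Sect. A 88 (1981).
\bibitem{Ba} E.J. Balder, Lectures on Young measure theory and its applications in economics, Rend. Istit. Mat. Univ. Trieste 31, suppl. 1 (2000).
\bibitem{BJ} F. Bouchut and F. James, One-dimensional transport equations with discontinuous coefficients, Nonlinear Anal. 32 (1998).
\bibitem{CG1} T. Claeys and T. Grava, Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann-Hilbert approach, Comm. Math. Phys. 286 (2009).
\bibitem{CG2} T. Claeys and T. Grava, Painlev\'e II asymptotics near the leading edge of the oscillatory zone for the Korteweg-de Vries equation in the small dispersion limit, Comm. Pure Appl. Math. 63 (2010).
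\bibitem{CG3} T. Claeys and T. Grava, Solitonic asymptotics for the Korteweg-de Vries equation in the small dispersion limit, SIAM J. Math. Anal. 42 (2010).
\bibitem{CERT} T. Congy, G.A. El, G. Roberti, and A. Tovbis, Dispersive hydrodynamics of soliton condensates for the Korteweg-de Vries equation, J. Nonlinear Sci. 33 (2023).
\bibitem{Cr} W. Craig, The trace formula for Schr\"odinger operators on the line, Comm. Math. Phys. 126 (1989).
\bibitem{DS} P. Deift and B. Simon, Almost periodic Schr\"odinger operators III, Comm. Math. Phys. 90 (1983).
\bibitem{DVZ} P. Deift, S. Venakides, and X. Zhou, New results in small dispersion KdV by an extension of the steepest descent method for Riemann-Hilbert problems, Int. Math. Res. Not. (1997).
\bibitem{DL} R.J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989).
\bibitem{Do} B. Doyon, Where solitons are in a KdV soliton gas, arXiv:2605.18093.
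\bibitem{DY} B. Doyon and T. Yoshimura, A note on generalized hydrodynamics: inhomogeneous fields and other concepts, SciPost Phys. 2 (2017).
\bibitem{D} B. Dubrovin, On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: universality of critical behaviour, Comm. Math. Phys. 267 (2006).
\bibitem{El} G.A. El, The thermodynamic limit of the Whitham equations, Phys. Lett. A 311 (2003).
\bibitem{EK} G.A. El and A.M. Kamchatnov, Kinetic equation for a dense soliton gas, Phys. Rev. Lett. 95 (2005).
\bibitem{FFM} H. Flaschka, M.G. Forest, and D.W. McLaughlin, Multiphase averaging and the inverse spectral solution of the Korteweg-de Vries equation, Comm. Pure Appl. Math. 33 (1980).
\bibitem{FM} M.G. Forest and D.W. McLaughlin, Modulations of perturbed KdV wavetrains, SIAM J. Appl. Math. 44 (1984).
\bibitem{GS} R.H.J. Grimshaw and N. Smyth, Resonant flow of a stratified fluid over topography, J. Fluid Mech. 169 (1986).
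\bibitem{GP} A.V. Gurevich and L.P. Pitaevskii, Nonstationary structure of a collisionless shock wave, Sov. Phys. JETP 38 (1974).
\bibitem{Ha} P. Hartman, Differential equations with non-oscillatory eigenfunctions, Duke Math. J. 15 (1948).
\bibitem{JM} R. Johnson and J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982).
\bibitem{Ka} A.M. Kamchatnov, On Whitham theory for perturbed integrable equations, Physica D 188 (2004).
\bibitem{KV} R. Killip and M. Vi\c{s}an, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019).
\bibitem{Ko} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984.
\bibitem{KP} S.B. Kuksin and A.L. Piatnitski, Khasminskii-Whitham averaging for randomly perturbed KdV equation, J. Math. Pures Appl. 89 (2008).
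\bibitem{LL} P.D. Lax and C.D. Levermore, The small dispersion limit of the Korteweg-de Vries equation I--III, Comm. Pure Appl. Math. 36 (1983).
\bibitem{LWZ} B. Li, T. Wang, and X. Zhao, Some uniform error analysis for gKdV equations in dispersionless limit regime before dispersive shock, arXiv:2608.18809.
\bibitem{MR} D. Masoero and A. Raimondo, Semiclassical limit for generalized KdV equations before the gradient catastrophe, arXiv:1107.0461.
\bibitem{Mu} F. Murat, Compacit\'e par compensation, Ann. Scuola Norm. Sup. Pisa 5 (1978).
\bibitem{O} L.A. Ostrovsky, Nonlinear internal waves in a rotating ocean, Oceanology 18 (1978).
\bibitem{V} S. Venakides, The Korteweg-de Vries equation with small dispersion: higher order Lax-Levermore theory, Comm. Pure Appl. Math. 43 (1990).
\bibitem{W} G.B. Whitham, Non-linear dispersive waves, Proc. Roy. Soc. London Ser. A 283 (1965).
\end{thebibliography}
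\end{document}
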